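\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\la}{la}
\DeclareMathOperator{\bef}{bef}
\DeclareMathOperator{\aft}{aft}
\DeclareMathOperator{\adj}{adj}

\begin{document}

\title{THE LINEAR ARBORICITY CONJECTURE FOR GRAPHS OF POLYLOGARITHMIC DEGREE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every sufficiently large graph on $n$ vertices with maximum degree $\Delta\ge(\log n)^C$ can be decomposed into $\lceil(\Delta+1)/2\rceil$ linear forests, where $C$ is an absolute constant. This proves the linear arboricity conjecture of Akiyama, Exoo and Harary in this range, including the tight case of odd $\Delta$. It removes the error term from a bound of $\Delta/2+O(\log n)$ due to Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser. The result can be viewed as the form that the Hamilton decomposition theorems for robust expanders take when no expansion is assumed.
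\end{abstract}

\maketitle

\section{Introduction}

A \emph{linear forest} is a graph whose components are paths. The \emph{linear arboricity} $\la(G)$ of a graph $G$ is the least number of linear forests into which its edges can be decomposed. The basic example comes from Hamilton decompositions: if one deletes a vertex from Walecki's decomposition of $K_{2k+1}$ into Hamilton cycles, one obtains a decomposition of $K_{2k}$ into $k$ Hamilton paths.

Walecki's theorem has been extended a long way. Osthus and Staden~\cite{OS} proved that every large regular robust outexpander of linear degree has an approximate Hamilton decomposition. K\"uhn and Osthus~\cite{KO} used this to obtain an exact decomposition, and with it Kelly's conjecture for large tournaments (see~\cite{KO2,CKLOT} for the undirected consequences). Some assumption such as expansion is unavoidable in these results, since a regular graph need not contain a Hamilton cycle. The following conjecture of Akiyama, Exoo and Harary~\cite{AEH} from 1980 predicts that if Hamilton cycles are replaced by linear forests, then no assumption is needed.

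\begin{conjecture}\label{LAC}
Every graph $G$ of maximum degree $\Delta$ satisfies $\la(G)\le\lceil(\Delta+1)/2\rceil$.
\end{conjecture}

Alon~\cite{Alon} proved that $\la(G)\le\Delta/2+o(\Delta)$. The error term was improved by Alon and Spencer~\cite{AS}, by Ferber, Fox and Jain~\cite{FFJ}, and by Lang and Postle~\cite{LP}, who reached $O(\sqrt\Delta\log^4\Delta)$. Recently Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser~\cite{CDG} obtained $\la(G)\le\Delta/2+O(\log n)$ for graphs on $n$ vertices. The exact bound is known for several special classes (see~\cite{CDG} for a list and~\cite{DK} for random graphs). In particular, Glock, K\"uhn and Osthus~\cite{GKO} proved it for dense quasirandom graphs, and Gao and Shan~\cite{GS} for graphs of minimum degree at least $(1/2+o(1))n$.

Our main result gives the exact bound for all graphs whose maximum degree is at least polylogarithmic.

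\begin{theorem}\label{main}
There are constants $C$ and $n_0$ for which the following holds. Suppose that $G$ is a graph on $n\ge n_0$ vertices with maximum degree $\Delta\ge(\log n)^C$. Then
\[
\la(G)\le\lceil(\Delta+1)/2\rceil .
\]
\end{theorem}

The bound is the same for $\Delta=2k-2$ and $\Delta=2k-1$, so the theorem is really a statement about odd $\Delta$. In that case there is no room to spare, and the linear arboricity is determined exactly.

\begin{corollary}\label{cor}
Let $G$ be as in Theorem~\ref{main}.
\begin{itemize}
\item[(i)] If $\Delta$ is odd or $G$ is regular, then $\la(G)=\lceil(\Delta+1)/2\rceil$.
\item[(ii)] If $\Delta$ is odd and $G$ is regular, then $G$ has a decomposition into $(\Delta+1)/2$ spanning linear forests such that every vertex is an end of exactly one of their paths.
\end{itemize}
\end{corollary}

For $G=K_{2k}$, the forests in (ii) have to be Hamilton paths. We use the Hamilton decomposition theorem of K\"uhn and Osthus only for parts of $G$ which are very close to this example. The remainder of the argument does not use the regularity lemma.

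Theorem~\ref{main} does not settle Conjecture~\ref{LAC} completely. The dependence on $n$ enters through union bounds and through a decomposition into expanders, and we have not been able to remove it. We make no attempt to optimise $C$.

Section~\ref{sec:sketch} outlines the proof. Section~\ref{sec:notation} contains notation and some facts about expansion, and Section~\ref{sec:tools} contains our main tools. We prove Theorem~\ref{main} in Section~\ref{sec:proof} and Corollary~\ref{cor} in Section~\ref{sec:cor}.

\section{Sketch of the proof of Theorem~\ref{main}}\label{sec:sketch}

Suppose that $G$ is $(2k-1)$-regular and attach a `half-edge' to every vertex. We need to decompose the resulting $2k$-regular graph into $2$-factors without cycles. A small set of vertices which is almost isolated from the rest of $G$ can be dealt with by induction and~\cite{KO2} (see Section~\ref{sec:isolated}), so assume there is no such set.

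The overall plan is that of~\cite{KO}. We set aside a sparse graph $A$, remove suitable $2$-factors from the rest until its degree is very small, and then use $A$ to absorb what is left. As in~\cite{Alon,OS}, the edges of $A$ wind around a blown-up cycle. In the spirit of the localisation in~\cite{OS}, each of the last forests is given its own interval of this cycle, in which all its paths are forced to end.

The main difficulty is the middle step. The graph $G$ may consist of many well connected parts, some of them bipartite, which are joined in an arbitrary way. Every $2$-factor must be exactly balanced on each bipartite part, and on average it may have only about one path for every $2k$ vertices.

We overcome this by \emph{peeling} $G$ (Section~\ref{sec:peel}). At each step we remove either the remaining edges at a vertex which has already lost more than half of its edges, or the edges of an expander (a \emph{piece}) which is almost a component of what remains. This orders the edges in time. We only use $2$-factors which take, roughly speaking, one edge from the earlier half and one edge from the later half at every vertex. Then the earliest edge of any cycle lies in a piece. Expansion allows us to put all the edges which the $2$-factor uses in a piece on a single cycle (or on two, if the piece is bipartite). If the vertices of the piece have many earlier edges, then such a cycle contains one of them, which is a contradiction. Otherwise the piece is almost a component of $G$ itself. So it has enough half-edges to give one to each $2$-factor, and this breaks the cycle.

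To construct such a $2$-factor, we first decide which edges outside the pieces it uses, and how many edges of each piece it uses at each vertex. This is a generalised matching problem. We show in Section~\ref{sec:slots} that its uniform fractional solution lies in the Edmonds--Johnson polytope. We round this solution at random, and then fill the pieces with random Hamilton cycles (Section~\ref{sec:fill}). Both steps are almost unbiased. So the pieces remain expanders as we iterate, and the same peeling can be used throughout.

\section{Notation and expansion}\label{sec:notation}

\subsection{Notation}
We omit floors and ceilings when they do not matter. Throughout, $L$ is large and all graphs have at most $e^L$ vertices. Put $c:=10^{-3}$, $\gamma:=10^{-2}$ and $\eps:=1/L$. For $0<y\le 1/L$, we write $x\ll y$ if $x\le y^K$ for a sufficiently large absolute constant $K$. Constants implied by $O(\cdot)$ are absolute, and $x=y\pm z$ means $|x-y|\le z$. An event holds \emph{with high probability} (whp) if it fails with probability $e^{-\omega(L)}$. So we may take union bounds over $e^{O(L)}$ such events, and conditioning on them changes probabilities by a negligible amount.

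For a set $S$ of vertices, $e(S)$ is the number of edges inside $S$ and $b(S)$ is the number of edges with exactly one end in $S$. We write $|Q|$ for the order of a graph $Q$ and $\adj(Q)$ for its adjacency matrix. The operator norm of a matrix $N$ is $\|N\|$, and $s_2(N)$ is its second largest singular value.

A \emph{graph with half-edges} is a simple graph together with at most one \emph{half-edge} at each vertex. A half-edge contributes one to the degree of its vertex, but is not counted by $e(S)$ or $b(S)$. Edges and half-edges are called \emph{elements}. An \emph{open $2$-factor} is a spanning $2$-regular subgraph with no cycle. Its edges form a linear forest.

\subsection{Concentration}
We will use the matrix form of Azuma's inequality.

\begin{theorem}[\cite{Tropp}]\label{azuma}
Let $X_1,\dots,X_m$ be a martingale difference sequence of symmetric $n\times n$ matrices with $X_i^2\preceq B_i^2$ for fixed symmetric $B_i$. Put $\sigma^2:=\|\sum_iB_i^2\|$. Then $\pr(\|\sum_iX_i\|\ge t)\le 2n\exp(-t^2/8\sigma^2)$.
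\end{theorem}

All our matrices have dimension at most $e^L$, so whp $\|\sum_iX_i\|\le L\sigma$. The case $n=1$ covers the scalar estimates we need. A uniformly random subset of given size of an $m$-set is a binomial random subset conditioned on an event of probability at least $1/(m+1)$. So we may apply these estimates to such subsets too.

\subsection{Expanding matrices}
A non-negative square matrix $W=(w_{ij})$ is \emph{$(\theta,\phi)$-expanding} if all its row and column sums are $1\pm\theta$ and $s_2(W)\le1-\phi$.

\begin{lemma}\label{stochastic}
If $W$ is $(\theta,\phi)$-expanding and $\theta\le\phi/4$, then there is a doubly stochastic matrix with entries $(1\pm4\theta/\phi)w_{ij}$.
\end{lemma}

\begin{proof}
Let $W$ be $m\times m$, and view it as a weighted bipartite graph on $2m$ vertices. By Weyl's inequality, the second smallest eigenvalue of its Laplacian is at least $(1-\theta)-(1-\phi)\ge\phi/2$. So the edges leaving a set $U$ of at most $m$ vertices have weight at least $\phi|U|/4$. The required correction is a flow in which each vertex has a demand of absolute value at most $\theta$, and these demands sum to zero. By the max-flow min-cut theorem, there is such a flow with capacities $(4\theta/\phi)w_{ij}$.
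\end{proof}

The next lemma shows that expansion survives when rows and columns are sampled, even if the two samples depend on each other. (See~\cite{Mu} for related statements and their history.)

\begin{lemma}\label{factor}
Let $N$ be a matrix with $s_2(N)\le1$ whose rows and columns have squared length at most $\theta$. Then there are positive semidefinite matrices $R_i$ and $C_j$, indexed by the rows and columns, such that
\[
\Big\|\sum R_i\Big\|,\Big\|\sum C_j\Big\|\le s_2(N),\qquad \Big\|\sum R_i^2\Big\|,\Big\|\sum C_j^2\Big\|\le\sqrt\theta,
\]
and for all $\alpha_i,\alpha_j'\ge0$ the second singular value of $\big(\sqrt{\alpha_i\alpha'_j}\,N_{ij}\big)$ is at most $\|\sum\alpha_iR_i\|^{1/2}\|\sum\alpha'_jC_j\|^{1/2}$.
\end{lemma}

\begin{proof}
Let $N=\sum_hs_hu_hv_h^T$ be a singular value decomposition. Put $r_i:=(\sqrt{s_h}\,u_h(i))_{h\ge2}$ and $c_j:=(\sqrt{s_h}\,v_h(j))_{h\ge2}$, and let $R_i:=r_ir_i^T$ and $C_j:=c_jc_j^T$. Then $\sum R_i$ is diagonal with entries $s_2,s_3,\dots$. Also $R_i^2=|r_i|^2R_i$, and $|r_i|^4\le\sum_hs_h^2u_h(i)^2\le\theta$ by Cauchy--Schwarz. The same holds for the $C_j$. The last assertion follows since $N$ differs from $(r_i^Tc_j)$ by a matrix of rank at most one.
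\end{proof}

\subsection{Extracting an expander}
Let $Q$ be a connected graph with at least one edge. Its \emph{classes} are its two vertex classes if it is bipartite. Otherwise it has the single class $V(Q)$. Let $N(Q)$ be the matrix with entry $(d_Q(u)d_Q(v))^{-1/2}$ for each edge $uv$, and zeros elsewhere. Here rows and columns are indexed by the two classes in the bipartite case, and by $V(Q)$ otherwise. We call $Q$ a \emph{$\phi$-expander} if $s_2(N(Q))\le1-\phi$.

We need two standard facts about the eigenvalues of the normalised adjacency matrix of a graph with degrees in $[1,d]$. If the second largest exceeds $1-\phi$, then some non-empty set $S$ containing at most half of the vertices has $b(S)\le2\sqrt\phi\,d|S|$ (Cheeger's inequality, see~\cite{Chung}). If the smallest is less than $-1+\phi$, then there are disjoint sets $X,Y$, not both empty, with $2e(X)+2e(Y)+b(X\cup Y)\le2\sqrt\phi\,d|X\cup Y|$ (Trevisan~\cite{Trev}).

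\begin{lemma}\label{extract}
Let $\phi\ll\delta\le1/L$, and let $\Gamma$ be a graph with all degrees in $[d/3,d]$. Then $\Gamma$ contains a $\phi$-expander $Q$ of minimum degree at least $d/8$ with $\sum_{v\in V(Q)}(d_\Gamma(v)-d_Q(v))\le\delta d|Q|$.
\end{lemma}

\begin{proof}
For a non-empty subgraph $Q$, let $\rho(Q)d|Q|$ be the sum in the statement, and put $f(Q):=\rho(Q)+10\sqrt\phi\log|Q|$. Suppose that $f(Q)\le\delta$ and that no subgraph of $Q$ has a smaller value of $f$. Deleting a vertex of degree less than $d/8$ would reduce the sum by at least $d/12$, and so would reduce $f$. So there is no such vertex. If $V(Q)=V_1\cup V_2$ is a partition with $0<|V_1|\le|V_2|$, then
\[
|Q|f(Q)\le\sum_{i=1,2}|V_i|f(Q[V_i])\le|Q|f(Q)+2b_Q(V_1)/d-10\sqrt\phi\,|V_1|\log2 .
\]
Hence $b_Q(V_1)\ge3\sqrt\phi\,d|V_1|$, and the second eigenvalue of $Q$ is at most $1-\phi$.

Now let $Q$ minimise $f$ among all subgraphs of $\Gamma$. Then $f(Q)\le f(\Gamma)\le10\sqrt\phi L$. We are done unless the smallest eigenvalue of $Q$ is less than $-1+\phi$. In that case take $X,Y$ as above. The bound on $b_Q$ shows that $|X\cup Y|>|Q|/2$. So the bipartite subgraph $Q'$ between $X$ and $Y$ has $\rho(Q')\le2\rho(Q)+2\sqrt\phi$, and thus $f(Q')\le\delta$. A subgraph of $Q'$ which minimises $f$ is as required.
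\end{proof}

\section{Tools for finding Hamilton cycles and linear forests}\label{sec:tools}

\subsection{Rounding generalised matchings}
Let $M$ be an integer matrix in which the absolute values in each column sum to at most $2$. Consider a system
\begin{equation}\label{system}
Mx=m,\qquad l\le x\le u,
\end{equation}
where $m,l,u$ are integer vectors. For a set $U$ of rows, let $\partial U$ be the set of columns whose entries in $U$ have odd sum. The \emph{slack} of $U$ at $x$ is $\sum_{e\in\partial U}\min\{x_e-l_e,u_e-x_e\}$. The description of the integer hull of~\eqref{system} by Edmonds and Johnson~\cite{EJ} (see~\cite[Chapter~36]{Sch}) immediately implies the following.

\begin{theorem}\label{EJ}
If $x$ solves~\eqref{system} and every non-empty set of rows has slack at least $1$, then $x$ is a convex combination of integer solutions.
\end{theorem}

We need a convex combination which is also concentrated. The proof follows the ideas of dependent rounding~\cite{GKPS} and swap rounding~\cite{CVZ}.

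\begin{lemma}\label{round}
Suppose that $x$ is a convex combination of integer solutions of~\eqref{system}. Then there is a random integer solution $X$ with $\ex X=x$ and the following property. Let $J$ be a set of at most $2e^L$ columns which are all non-zero in some common row, and whose variables lie in $\{0,1\}$ in every integer solution. Let $B_e$, $e\in J$, be symmetric matrices. Then whp
\[
\Big\|\sum_{e\in J}(X_e-x_e)B_e\Big\|=O(L^2)\Big\|\sum_{e\in J}B_e^2\Big\|^{1/2}.
\]
\end{lemma}

\begin{proof}
We first describe how to merge two integer solutions $y,y'$. Write $y-y'$ as a sum of signed unit vectors without cancellation. Each of these has at most two signed \emph{ends}, one for each unit in its image under $M$. In every row, pair the positive ends with the negative ends. This partitions the unit vectors into trails, and the sum of each trail lies in the kernel of $M$. Choose the pairing with the most trails. If a trail passed through a row three times, then two passes would have the same direction, and exchanging their partners would split the trail in two. So each trail has at most four ends in each row.

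Add each trail to $y'$ independently with probability $1/2$. The result $y''$ is an integer solution with mean $(y+y')/2$. Put $\sigma^2:=\|\sum B_e^2\|$. Each $e\in J$ lies in at most one trail, and each trail meets $J$ at most four times. Since $(B_1+\dots+B_4)^2\preceq4(B_1^2+\dots+B_4^2)$, Theorem~\ref{azuma} shows that whp $\|\sum_{e\in J}(y''_e-(y_e+y'_e)/2)B_e\|\le2L\sigma$.

Now take $2^{10L}$ independent random integer solutions with mean $x$, and merge them along a complete binary tree to obtain $X$. Whp their average is within $e^{-2L}$ of $x$ in each coordinate in $J$, which gives an error of at most $\sigma$. Whp each of the $10L$ levels of the tree adds an error of at most $2L\sigma$.
\end{proof}

\subsection{Random Hamilton cycles}
The next lemma finds an almost unbiased Hamilton cycle in an expanding matrix. The switching structure in its proof is a directed variant of the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy. See M\"uyesser~\cite{Mu} for an account of these, and~\cite{Mu,BJ} for Hamilton cycles in undirected graphs with similarly weak expansion.

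\begin{lemma}\label{hamilton}
Let $\theta\ll\beta\ll\phi\le1/L$. Let $W$ be a $(\theta,\phi)$-expanding $m\times m$ matrix with entries at most $\theta$. Then there is a random permutation $\pi$ of $[m]$, consisting of a single cycle with $w_{i\pi(i)}>0$ for all $i$, such that each row and each column of $\big(|\pr(\pi(i)=j)-w_{ij}|\big)$ has sum at most $\beta$.
\end{lemma}

\begin{proof}
View $W$ as a weighted digraph, and note that $m\ge1/(2\theta)$. Put $\sigma_3:=\beta^3$, $\sigma_2:=\sigma_3^3$ and $s:=\sigma_2^2m$. Apply Lemma~\ref{factor} to $W$. Call a set $U$ of size $um$ \emph{typical} if each row and each column of $W$ has weight $(1\pm10\sigma_3)u$ on $U$, and both $\sum_{i\in U}R_i$ and $\sum_{j\in U}C_j$ have norm at most $(1-\phi/2)u$. If $U,U'$ are typical sets of the same size $um$, then $W[U,U']/u$ is $(10\sigma_3,\phi/2)$-expanding. So Lemma~\ref{stochastic} gives a doubly stochastic matrix $P(U,U')$ with entries $(1\pm\beta')w_{ij}/u$, where $\beta':=80\sigma_3/\phi$. Its second singular value is at most $1-\phi/4$. Theorem~\ref{azuma} implies the following.
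\begin{itemize}
\item[($\star$)] Suppose that $R\subseteq[m]$ omits at most $2\sigma_3m$ vertices, and weight at most $3\sigma_3$ from each row and column. Then a uniformly random subset of $R$ of any given size at least $s$ is typical whp.
\end{itemize}
Choose disjoint sets $I,O,X,Y,T$ of sizes $s,s,\sigma_2m,\sigma_2m,\sigma_3m$ uniformly at random, and condition on all of them being typical.

\smallskip
\emph{Step 1: switchers.} Let $r:=2\lceil L\rceil$. After deleting at most $2rs$ vertices, the edges from $X$ to $Y$ still have weight at least $\sigma_2^2m/2$. So they form a bipartite graph of average degree at least $\sigma_2/(2\theta)$. By the Bondy--Simonovits theorem~\cite{BS}, every graph with $n$ vertices and more than $100rn^{1+1/r}$ edges contains a cycle of length $2r$. So we can greedily find $s-1$ disjoint such cycles. Each has vertices $x_1,\dots,x_r\in X$ and $y_1,\dots,y_r\in Y$, and edges $x_iy_i$ and $x_iy_{i+1}$, with indices modulo $r$.

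We will connect $y_i$ to $x_{i+1}$ by a path for $3\le i\le r$. The result is a \emph{switcher} with entrances $x_2,x_3$ and exits $y_1,y_2$. It has two states. If we use the edges $x_iy_i$, then it is covered by two paths, from $x_2$ to $y_2$ and from $x_3$ to $y_1$. If we use the edges $x_iy_{i+1}$, then it is covered by two paths, from $x_2$ to $y_1$ and from $x_3$ to $y_2$, because $r$ is even.

We will also connect two vertices of $I$ to the entrances of the first switcher. To the entrances of each further switcher we connect a new vertex of $I$ and one exit of the previous switcher. The remaining $s$ exits are connected to the vertices of $O$. Every choice of states then gives $s$ disjoint paths from $I$ to $O$ which cover the whole structure.

\smallskip
\emph{Step 2: connections.} Each connection will have $t_0$ or $t_0+1$ interior vertices, all in $T$, where $t_0:=\lceil L^2/\phi\rceil$. There are at least $s$ connections. So we can prescribe their lengths in such a way that the number of vertices outside the structure will be divisible by $s$.

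Let $P:=P(T,T)$. For $j\ge t_0/4$, all entries of $P^j$ are $(1\pm1/2)/|T|$. Consider a connection from $x$ to $y$ with $t$ interior vertices. Let $a_x$ and $b_y$ be row $x$ and column $y$ of $W$, restricted to $T$ and normalised to have sum $1$. Choose $v_1,\dots,v_t\in T$ with probability proportional to $a_x(v_1)P(v_1,v_2)\cdots P(v_{t-1},v_t)b_y(v_t)$, independently for different connections. The normalising sum is at least $1/(2|T|)$. Hence
\[
\pr(v_j=v)\le3(a_xP^{j-1})(v)\ \text{ if } j\le t/2,\qquad \pr(v_j=v)\le3(P^{t-j}b_y)(v)\ \text{ if } j>t/2 .
\]
By typicality, the sum of the $a_x$ over all connections has entries $O(\sigma_2/\sigma_3)$, and so does the sum of the $b_y$. As $P$ is doubly stochastic, the expected number of walks through any given vertex is $O(t_0\sigma_2/\sigma_3)$.

Next, for $i<j$, one of the three parts into which $i$ and $j$ divide the walk has length at least $t_0/4$. All entries of $P$, $a_x$ and $b_y$ are $O(\theta/\sigma_3)$. Bounding the long part as above gives $\pr(v_i=v_j)=O(\theta/\sigma_3)$.

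Define a bad event for each specific walk which repeats a vertex, and for each specific pair of intersecting walks for two different connections. The bad events involving a given connection have total probability $O(t_0^2\theta/\sigma_3+t_0^2\sigma_2/\sigma_3)\le1/8$. Each bad event involves at most two connections. So by the asymmetric local lemma~\cite{AS} we can avoid all of them.

\smallskip
\emph{Step 3: the cycle.} Let $R$ be the set of vertices outside the structure. Partition it uniformly at random into sets $U_1,\dots,U_q$ of size $s$. By ($\star$) we may condition on all of them being typical. Put $U_0:=O$ and $U_{q+1}:=I$. For $0\le h\le q$, Birkhoff's theorem gives a random perfect matching from $U_h$ to $U_{h+1}$ with edge probabilities $P(U_h,U_{h+1})$. Together with any choice of states, these matchings form a permutation in which every cycle meets the structure.

Let $\pi$ be given by a choice of states with the fewest cycles. If the two paths of a switcher lay on different cycles, then changing its state would merge them. So each switcher lies on one cycle. Consecutive switchers are connected, so $\pi$ is a single cycle.

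Call an edge of $\pi$ ordinary if both its ends lie in $R$. Given $R$, the probability that $ij$ is an ordinary edge is at most
\[
(1+e^{-L})\,\frac{qs^2}{|R|(|R|-1)}\,(1+\beta')\frac{m}{s}\,w_{ij}\le(1+2\beta')w_{ij}.
\]
The probability that the edge leaving a given vertex is not ordinary is $O(\sigma_3)$. So $\sum_j\max\{\pr(\pi(i)=j)-w_{ij},0\}=O(\beta')$. Since $\sum_j\pr(\pi(i)=j)=1$ and $\sum_jw_{ij}=1\pm\theta$, the bound for rows follows. The bound for columns follows in the same way.
\end{proof}

\subsection{Linear forests with levels}
We will apply the following lemma twice: once to build the absorbing graph, and once to use it.

\begin{lemma}\label{levels}
Let $t\ge L$, $\eps/4\le\zeta\le\eps$, $\kappa\ll1/t$ and $r\ge\kappa^{-3}$. Let $H$ be an oriented graph with disjoint vertex sets $Z^+,Z^-$. Suppose that every in- and outneighbourhood in $H$ has $(1\pm\kappa)r$ vertices, with $(\zeta\pm\kappa)r$ of them in each of $Z^+$ and $Z^-$. Let $j=0$ or $j=t/10$, and let $J$ be a $2j$-regular graph with half-edges on $V(H)$ which is edge-disjoint from $H$. Then $H\cup J$ contains edge-disjoint linear forests $F_1,\dots,F_t$ which cover all edges of $J$, such that the subgraph $A$ of $H$ used by them satisfies
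\[
t-j-1_{Z^\pm}(v)\le d_A^\pm(v)\le t-j\quad\text{for all }v.
\]
If $j=0$, then we can also ensure the following.
\begin{itemize}
\item[(i)] Each $F_i$ consists of directed paths with fewer than $4t/\zeta$ edges.
\item[(ii)] There are disjoint sets $Z_i^\pm\subseteq Z^\pm$ with $d^\pm_{F_i}(v)=0$ for $v\in Z_i^\pm$. For each $h\in[t]$, every in- and outneighbourhood in $A$ contains $\zeta t/4\pm L^2\sqrt t$ vertices of each of $\bigcup_{i\ne h}Z_i^+$ and $\bigcup_{i\ne h}Z_i^-$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\sigma:=\zeta/4t$. Let $\mu:=1$ if $j=0$ and $\mu:=9/10$ otherwise. Choose an integer $g$ with $\mu-4\sigma\le g\sigma\le\mu-3\sigma$. Each $v\in Z^\pm$ independently picks a uniformly random colour $i\in[t]$. It joins $Z_i^\pm$ with probability $1/4$, and otherwise it is \emph{optional} for $i$.

If $j>0$, join the half-edges of $J$ in pairs and apply Petersen's theorem. This decomposes $J$ into $j$ $2$-factors with half-edges. Orient their components consistently and give each $2$-factor its own palette of ten colours. Give each element a uniformly random colour from its palette which was not picked by any of its ends. On each cycle, one designated edge is coloured last and also avoids the colour of its predecessor. By symmetry, each element gets each colour of its palette with probability $1/10$.

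Fix a colour $i$. The edges of colour $i$ partition the vertex set into directed paths, and each vertex which picked $i$ forms a trivial path. Give level $0$ to the vertices in $Z_i^-$ and level $g+1$ to those in $Z_i^+$. Give every other path an independent uniformly random level in $[g]$. A vertex has an \emph{out-slot} if it has no outgoing element of colour $i$ and is not in $Z_i^+$. This slot is optional if the vertex lies in $Z^+$ and is optional for $i$. Otherwise it is \emph{required}. Define in-slots in the same way, using $Z^-$.

Whether a vertex has a slot of a given kind depends on $O(1)$ independent choices, each of which affects $O(1)$ vertices. Given the paths, distinct out-slots get independent levels, as do distinct in-slots. So whp each neighbourhood in $H$ contains $(\rho\pm O(\kappa))r$ slots of each of the following kinds, where
\begin{itemize}
\item $\rho=\sigma$ for the out-slots of level $0$, and for the in-slots of level $g+1$;
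\item $\rho=(\mu-2\sigma)/g\ge\sigma(1+\sigma)$ for all out-slots, or all in-slots, of a given level in $[g]$;
\item $\rho=(\mu-5\sigma)/g\le\sigma(1-\sigma)$ for the required ones among these.
\end{itemize}
All these densities are $\sigma(1\pm3\sigma)$. The estimates remain true if we delete $t$ in- and outedges at each vertex.

We construct the $F_i$ in turn. For $0\le h\le g$, consider the bipartite graph of unused edges of $H$ from the out-slots of level $h$ to the in-slots of level $h+1$. The degree of any required slot is at least the number of required neighbours of any slot on the other side. So if the required slots on one side each spread weight $1$ evenly over their edges, we obtain a fractional matching which saturates them. Its weights are at most $1/((1-4\sigma)\sigma r)$. This holds for either side. By Hoffman's circulation theorem (see~\cite{Sch}), there is then one fractional matching, with the same bound on its weights, which saturates the required slots on both sides. Choose a random matching with these edge probabilities. It covers all required slots.

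Let $F_i$ consist of these matchings and the edges of colour $i$. The matchings increase the level, so $F_i$ is a linear forest. The degree bounds and (i) are immediate.

For (ii), we may also assume the following. Let $Y$ be one of the sets in (ii). For every colour and every level in $[g]$, each neighbourhood in $H$ contains $(\zeta/4\pm O(1/t))\sigma r$ vertices of $Y$ with a slot of that level. Also, each vertex has level $1$ or $g$ in $O(L\sqrt t)$ colours. Suppose that $v$ has a required out-slot of level less than $g$ in colour $i$. By the bound on the weights, its successor in $F_i$ is within total variation distance $O(\sigma)$ of uniform on the available candidates. So whatever the earlier forests are, this successor lies in $Y$ with probability $\zeta/4\pm O(1/t)$. Now Theorem~\ref{azuma} gives (ii) for outneighbourhoods. The argument for inneighbourhoods is the same.
\end{proof}

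\subsection{Almost isolated sets}\label{sec:isolated}
We need the following special case of the Hamilton decomposition theorem of K\"uhn and Osthus.

\begin{theorem}[\cite{KO,KO2}]\label{KO}
Every sufficiently large $r$-regular graph on $n$ vertices with $r\ge2n/3$ and $r$ even has a Hamilton decomposition.
\end{theorem}

Let $\Delta=2k-1$, and let $G$ have maximum degree at most $\Delta$. A non-empty set $S\subseteq V(G)$ is \emph{reducible} if $|S|\le1.1\Delta$ and $\Delta|S|-2e(S)<c\Delta$.

\begin{lemma}\label{reduce}
Let $k$ be large, and suppose that $G$ has a reducible set $S$. Suppose also that all graphs with fewer vertices than $G$ and maximum degree at most $\Delta$ have linear arboricity at most $k$. Then $\la(G)\le k$.
\end{lemma}

\begin{proof}
Each vertex of $S$ has more than $(1-c)\Delta$ neighbours in $S$. So $|S|>c\Delta$, some vertex has $\Delta$ neighbours in $S$, and $|S|\ge2k$. Add pendant edges until all vertices of $S$ have degree $\Delta$. Now $b(S)<c\Delta$ and $b(S)\equiv|S|\pmod2$. Delete the edges inside $S$, and the vertices of $S$ which become isolated. The resulting graph has fewer vertices than $G$, so it has a colouring with $k$ linear forests. We extend this colouring to $G[S]$.

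Call a colour \emph{special} if it appears on an edge leaving $S$. For such a colour $i$, let $\tau_i\in\{1,2\}$ have the same parity as the number of these edges. Declare one more colour, say $0$, to be special. Let $k'$ be the number of non-special colours, and choose $\tau_0$ so that $\sum_i\tau_i=|S|-2k'$. Then $\tau_0$ is even and $2\le\tau_0\le0.11\Delta$. Choose disjoint sets $T_i\subseteq S$ with $|T_i|=\tau_i$, consisting of vertices with no neighbour outside $S$.

We treat the special colours $i$ in turn. Let $S'$ be the set of vertices of $S$ with at most one edge of colour $i$. Replace each non-trivial path of colour $i$ with both ends in $S$ by a virtual edge between its ends. Next consider the vertices of $T_i$, together with the ends in $S$ of those paths of colour $i$ which have exactly one end in $S$. Their number is even and positive. Pair them up by further virtual edges. Altogether we have a matching of at most $0.06\Delta$ virtual edges on $S'$.

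The uncoloured edges inside $S'$ form a graph of minimum degree at least $0.99\Delta$. By a theorem of P\'osa~\cite{Posa}, in a graph on $n$ vertices with minimum degree at least $(n+h)/2$, every matching of size $h$ lies on a Hamilton cycle. So there is a Hamilton cycle on $S'$ through all the virtual edges. Give its other edges colour $i$. There is a virtual edge of the second kind, so colour $i$ is still a linear forest. It has degree $1$ on $T_i$ and degree $2$ on $S\setminus T_i$.

At the end, the uncoloured graph on $S$ has degree $2k'$ on $\bigcup T_i$ and degree $2k'-1$ at the other $2k'$ vertices. Join a new vertex to the latter, apply Theorem~\ref{KO}, and delete the new vertex again. This gives $k'$ Hamilton paths of $G[S]$, which receive the non-special colours.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{Setting aside the absorbing graph}\label{sec:absorber}
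Let $k$ be large and $\Delta:=2k-1$. Choose parameters with
\[
1/k\ll1/a\ll1/\ell\ll\theta\ll\beta\ll\eta\ll\phi\ll\delta\ll\eps=1/L .
\]
We can take all of them to be fixed powers of $L$, with $L=k^{1/C_0}$ for an absolute constant $C_0$. It suffices to show that every graph with at most $e^{L/2}$ vertices and maximum degree at most $\Delta$ has linear arboricity at most $k$. Theorem~\ref{main} then follows with $C=2C_0$.

Let $G^*$ be a counterexample with the fewest vertices. By Lemma~\ref{reduce} it has no reducible set. Take $2\Delta$ copies of $G^*$ and split them into two equal groups. For each vertex $v$, add a $(\Delta-d_{G^*}(v))$-regular bipartite graph between the copies of $v$ in the two groups. The resulting graph $G$ is $\Delta$-regular and has at most $e^L$ vertices. No added edge lies in a triangle. A reducible set induces a connected graph in which every edge lies in a triangle, so it would lie within one copy of $G^*$. Hence $G$ has no reducible set. In other words,
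\begin{equation}\label{boundary}
b_G(S)\ge c\Delta\quad\text{whenever }1\le|S|\le1.1\Delta .
\end{equation}
We will obtain a contradiction by showing that $\la(G)\le k$.

Put $a':=a-9\ell$ and $p:=4aLa'$. Independently, give each vertex a uniformly random label in $\mathbb Z_p$, put each vertex into $Z^+$ or into $Z^-$ with probability $\eps$ each, and call each edge \emph{usable} with probability $1/2$. Let $H$ consist of the usable edges whose ends have consecutive labels, directed from label $i$ to label $i+1$. Whp $H$ satisfies the conditions of Lemma~\ref{levels} with $t=a$, $\zeta=\eps$, $\kappa=k^{-1/4}$ and $r=\Delta/2p$. Whp each vertex has at most $3\eps\Delta$ neighbours in $Z^+\cup Z^-$. Finally, let $S(v)$ be the set of vertices with at least $0.6\Delta$ neighbours in $N_G(v)$. By~\eqref{boundary}, whp each $S(v)$ of size at most $1.1\Delta$ is left by at least $c\Delta/3$ unusable edges. Fix such an outcome.

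Apply Lemma~\ref{levels} with $j=0$ to obtain $A=F_1\cup\dots\cup F_a$ and sets $Z_i^\pm$. Each vertex has total degree $2a$ or $2a-1$ in $A$. Obtain $G_0$ from $G$ by deleting the edges of $A$ and adding a half-edge at each vertex of the former kind. Then $G_0$ is $d$-regular, where $d:=2k-2a$. Moreover, the following hold in $G_0$.
\begin{itemize}
\item[(G1)] Each vertex has at most $4\eps d$ neighbours without a half-edge.
\item[(G2)] $b(S)\ge cd/4$ whenever $1\le|S|\le1.1d$.
\end{itemize}
Indeed, suppose that $S$ violates (G2). Then in $G$ every vertex has at most $c\Delta/2$ edges across the cut defined by $S$. This implies that $S=S(v)$ for any $v\in S$. But the unusable edges leaving $S(v)$ all lie in $G_0$, a contradiction.

Sections~\ref{sec:peel}--\ref{sec:fill} prove the following.

\begin{proposition}\label{bulk}
$G_0$ contains $d/2-\ell$ open $2$-factors, no two of which share an element.
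\end{proposition}

\subsection{Peeling}\label{sec:peel}
In this section we work in $G_0$. A \emph{near-clique} is a non-empty set $S$ with $|S|\le1.1d$ and $b(S)\le\sqrt\delta\,d^2$, such that a vertex lies in $S$ if and only if it has more than $(1/2+\gamma)d$ neighbours in $S$. All but $O(\sqrt\delta)d$ vertices of a near-clique $S$ have at least $0.99d$ neighbours in $S$. So $G_0[S]$ is connected and not bipartite, and the squares of the entries of $N(G_0[S])$ sum to at most $1.2$. Hence $G_0[S]$ is a $(1/2)$-expander. Fix a maximal family of disjoint near-cliques. From now on, the term refers to members of this family.

We now remove all edges of $G_0$ in a sequence of steps. The \emph{time} of an edge is the number of the step in which it is removed. First we remove $G_0[S]$ for each near-clique $S$ in turn. Then we repeat the following until all vertices have been peeled.
\begin{itemize}
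\item If some unpeeled vertex $u$ has at most $(1/2-2\gamma)d$ remaining edges, then \emph{peel} $u$ by removing them. These edges are called \emph{loose}, and they are \emph{owned} by $u$.
\item Otherwise apply Lemma~\ref{extract} to the remaining graph on the unpeeled vertices, and remove the edges of the resulting expander.
\end{itemize}
The expanders which we remove, including the graphs $G_0[S]$, are the \emph{pieces}. Each piece is a $\phi$-expander of minimum degree at least $d/8$. So each vertex lies in at most $8$ pieces.

For a vertex $v$ of a piece $Q$, let $\bef_Q(v)d$ and $\aft_Q(v)d$ be the numbers of edges at $v$ which are removed before and after $Q$. Then $\bef_Q(v)\le1/2+2\gamma$. Write $\bef(Q)$ and $\aft(Q)$ for the averages of these quantities over $V(Q)$. A near-clique has $\bef(Q)=0$ and $\aft(Q)\le2\sqrt\delta$. Every other piece has $\aft(Q)\le\delta$. Call $Q$ a \emph{root} if $\bef(Q)\le\eps$.

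\begin{claim}\label{structure}
\begin{itemize}
\item[(i)] For each class $K$ of a root $Q$ there is a set $H_K$ of half-edges, at vertices of $K$ with degree at least $0.9d$ in $Q$, such that $(1-O(\eps))d\le|H_K|\le1.05d$. If $Q$ is not bipartite and $|Q|>1.08d$, then $|H_K|=1.05d$.
\item[(ii)] If a piece $Q$ is not a near-clique and $|Q|\le1.08d$, then $\bef(Q)>\delta$.
\item[(iii)] Every near-clique $S$ satisfies $d|S|-2e(S)\ge(1+c/10)d$.
\end{itemize}
\end{claim}

\begin{proof}
A root $Q$ has average degree $(1-O(\eps))d$. So all but $O(\eps)|Q|$ of its vertices have degree at least $0.9d$ in $Q$. By (G1) and double counting, all but $O(\eps)|Q|$ of these have a half-edge. Also $|Q|\ge(1-O(\eps))d$. If $Q$ is bipartite, then $|Q|\ge(2-O(\eps))d$, and each class has at least $e(Q)/d=(1/2-O(\eps))|Q|$ vertices. This gives (i).

For (iii), note that $d|S|-2e(S)$ equals $b(S)$ plus the number of half-edges at $S$. If $|S|\le(1-c/10)d$, then $b(S)\ge|S|(d-|S|)\ge2d$. Otherwise there are at least $(1-c/10-O(\eps))d$ half-edges at $S$, and (iii) follows from (G2).

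Suppose that (ii) fails. Then $b(V(Q))=O(\delta)d^2$. Let $K$ be the set of vertices of $Q$ with at least $0.9d$ neighbours in $V(Q)$. Let $B$ consist of $V(Q)\setminus K$ and all vertices outside $Q$ with at least $0.1d$ neighbours in $V(Q)$. Then $|B|=O(\delta)d$. Among all sets $S$ with $K\subseteq S\subseteq K\cup B$, take a smallest one which maximises $e(S)-(1/2+\gamma)d|S|$. Then $S$ satisfies the definition of a near-clique: the condition on neighbours holds in $B$ by the choice of $S$, and elsewhere because $B$ is small.

So $S$ meets some member $S'$ of our maximal family. A common vertex has at least $2\gamma d$ neighbours in $S\cap S'$. One of these has at least $0.99d$ neighbours in each of $S$ and $S'$, so $|S\cap S'|\ge0.9d$. Thus at least $0.8d$ vertices of $Q$ lie in $S'$, and each of them has $\bef_Q(v)>1/2$. This contradicts $\bef(Q)\le\delta$.
\end{proof}

Give the half-edges in $H_K$ the same time as their root. Call all other half-edges \emph{ordinary}, and give them time $0$. Note that a vertex with a half-edge in some $H_K$ lies in only one piece.

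\subsection{Removing open $2$-factors one at a time}\label{sec:iterate}
We keep track of the following sets of elements of $G_0$:
\begin{itemize}
\item[(T1)] the elements at a given vertex up to a given time;
\item[(T2)] the edges from a given vertex to a given near-clique;
\item[(T3)] the sets $H_K$, and the edge sets of the near-cliques.
\end{itemize}
A $D$-regular spanning subgraph $G'$ of $G_0$ is \emph{good} if
\[
\frac{|\cT\cap G'|}{D}=\frac{|\cT|}{d}\pm\eta\qquad\text{and}\qquad\Big\|\frac{\adj(Q\cap G')}{D}-\frac{\adj(Q)}{d}\Big\|\le\eta
\]
for every such set $\cT$ and every piece $Q$.

\begin{lemma}\label{step}
Let $G'$ be good and $D$-regular, where $D>2\ell$. Then there is a random open $2$-factor $F$ of $G'$ such that
\begin{itemize}
\item[(i)] for each vertex $v$, the sum of $|\pr(e\in F)-2/D|$ over all elements $e$ of $G'$ at $v$ is $O(\beta)$;
\item[(ii)] for each $\cT$ as in {\rm(T3)}, the quantity $|\cT\cap F|-2|\cT\cap G'|/D$ has absolute value at most $4$, and its expectation has absolute value at most $\beta$.
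\end{itemize}
\end{lemma}

Let us first see why this implies Proposition~\ref{bulk}. Start with $G_0$, and remove random open $2$-factors given by Lemma~\ref{step} as long as the graph is good and $D>2\ell$. In one step, $|\cT\cap G'|/D$ changes by
\[
\frac{2|\cT\cap G'|/D-|\cT\cap F|}{D-2}.
\]
This is $O(1/D)$, and its conditional expectation is $O(\beta/D)$. The same holds in norm for $\adj(Q\cap G')/D$. For the expectation we use (i), since the norm of a symmetric matrix is at most its largest absolute row sum. By Theorem~\ref{azuma}, whp each tracked quantity changes by $O(\beta\log d+L/\sqrt\ell)<\eta$ over any initial part of the process. So whp the process continues until $D=2\ell$.

It remains to prove Lemma~\ref{step}. In Sections~\ref{sec:slots} and~\ref{sec:fill}, all elements, degrees and sets $H_K$ are taken in $G'$. The quantities $\bef$ and $\aft$ still refer to $G_0$.

\subsection{Choosing the slots}\label{sec:slots}
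Order the $D$ elements at each vertex $v$ by time, breaking ties arbitrarily. Call the first $\lfloor(1/2-\gamma)D\rfloor$ of them \emph{early} and the last $\lfloor(1/2-\gamma)D\rfloor$ \emph{late}. Create two \emph{copies} $v^-,v^+$ of $v$. An early element gives weight $2/D$ to $v^-$, a late element gives weight $2/D$ to $v^+$, and every other element gives weight $1/D$ to each copy. So each copy receives weight $1$. The edges owned by $v$ come after all its other elements. Since $G'$ is good, there are at most $(1/2-2\gamma+\eta)D$ of them, so they are all late.

We define a system of the form~\eqref{system}, together with a solution $x$. It has the following variables.
\begin{itemize}
\item For each loose edge $uv$ owned by $u$, and each copy of $v$ to which it gives weight, there is a variable incident to $u^+$ and this copy. Its value is that weight.
\item For each ordinary half-edge at $v$, there is a variable incident to $v^-$, with value $2/D$.
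\item For each piece $Q$, each $v\in V(Q)$ and each copy of $v$, there is a \emph{slot variable} incident to this copy. Its value is the weight given to the copy by the elements with the time of $Q$. We omit it if this is zero.
\item For each piece $Q$ there is a variable $z_Q$, with value $2e(Q)/D$.
\item For each class $K$ of a root there is a variable $\tau_K$, with value $2|H_K|/D$.
\end{itemize}
There is a row for each copy, saying that the variables incident to it sum to $1$. There is also a row for each class $K$ of each piece $Q$. It says that the slot variables of $Q$ at the vertices of $K$ sum to $z_Q+\tau_K$ if $Q$ is bipartite, and to $2z_Q+\tau_K$ otherwise. (If $Q$ is not a root, we omit $\tau_K$.) We require that $1\le\tau_K\le4$. If $Q$ is a near-clique, we require that $z_Q$ lies between the floor and the ceiling of its value in $x$. All other variables have lower bound $0$ and a very large upper bound. By Claim~\ref{structure}(i), we have $2-O(\eps)\le\tau_K\le2.2$ in $x$. So $x$ is indeed a solution.

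\begin{claim}\label{polytope}
$x$ is a convex combination of integer solutions.
\end{claim}

\begin{proof}
By Theorem~\ref{EJ}, it suffices to derive a contradiction from a non-empty set $U$ of rows with slack less than $1$. The two classes of a bipartite piece $Q$ are both inside $U$ or both outside, since $z_Q\ge1$. So it makes sense to say that a piece lies in $U$. Each class $K$ of a root in $U$ contributes $\tau_K-1\ge1-O(\eps)$ to the slack. So $U$ contains at most one root. This root is not bipartite, and by Claim~\ref{structure}(i) it has at most $1.08d$ vertices. Let $\omega<1$ be the total value of the variables in $\partial U$ other than the $\tau_K$.

Let $X$ be the set of vertices with both copies in $U$, and $X'$ the set of those with at least one. A vertex of $X'\setminus X$ contributes at least $2\gamma$ to $\omega$, through its elements which are neither early nor late. So $|X'\setminus X|\le50$.

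Let $S$ be the near-clique in $U$ if there is one, and otherwise let $S:=\emptyset$. Let $Q$ be the earliest piece in $U$ other than this near-clique. If there is none, regard $Q$ as an empty piece which comes after all other steps. Let $Y$ be the set of vertices of $X'\setminus S$ which are peeled before $Q$. Call an element at $v\in X\setminus S$ \emph{old} at $v$ if either $v\in Y$ and $v$ does not own it, or $v\in V(Q)$ and it is earlier than $Q$.

An old element is a half-edge, an edge of a piece outside $U$, or a loose edge owned by its other end. So it either contributes $2/D$ to $\omega$, or it is a loose edge owned by a vertex of $S\cup Y$. Since $G'$ is good, $O(\sqrt\delta)|S|D$ edges leave $S$. Each vertex of $Y$ owns at most $(1/2-\gamma)D$ edges, and each vertex of $Y\cap X$ has at least $(1/2+\gamma)D$ old elements. Counting the old elements at all vertices and dividing by $D$, we get
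\begin{equation}\label{old}
2\gamma|Y|+\sum_{v\in(V(Q)\cap X)\setminus S}(\bef_Q(v)-\eta)\le30+O(\sqrt\delta)|S| .
\end{equation}

Suppose that $Q$ is not empty, so that $|Q|\ge d/8$. Each vertex of $V(Q)\setminus X'$ contributes at least $1/5$ to $\omega$, so $|V(Q)\setminus X|\le55$. Each vertex of $V(Q)\cap S$ has at least $d/8$ edges leaving $S$ in $G_0$, so there are $O(\sqrt\delta)|S|$ such vertices. If $S=\emptyset$, then~\eqref{old} gives $\bef(Q)\le\delta$. So $Q$ is a root in $U$, and thus $|Q|\le1.08d$. This contradicts Claim~\ref{structure}(ii). If $S\ne\emptyset$, then~\eqref{old} gives $\bef(Q)=O(\sqrt\delta)$. So $Q$ is a second root in $U$, which is also impossible. Hence $Q$ is empty and $Y=X'\setminus S$.

If $S=\emptyset$, then $U$ consists only of copies, and $|U|=O(1)$ by~\eqref{old}. A single copy has slack $1$. Otherwise the slack is $|U|-O(1/D)>1$, since $G'$ is simple. Both cases give a contradiction.

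So $S\ne\emptyset$. Then $\omega=O(\eps)$, which forces $X'=X\supseteq S$. Suppose that $Y\ne\emptyset$, and let $y$ be the vertex of $Y$ which is peeled first. It has at least $(1/2+2\gamma-\eta)D$ old elements. All but $O(\eps)D$ of them are edges to $S$. But $y\notin S$, so by (T2) it has at most $(1/2+\gamma+\eta)D$ neighbours in $S$. Hence $X=S$. Now each half-edge at $S$ and each edge leaving $S$ contributes $2/D$ to $\omega+\tau_S$. So the slack of $U$ is
\[
\omega+\tau_S-1=2\big(|S|-2e(S)/D\big)-1\ge2(1+c/10-2\eta)-1>1,
\]
by (T3) and Claim~\ref{structure}(iii). This is the final contradiction.
\end{proof}

Choose a random integer solution as in Lemma~\ref{round}. Each copy now selects a loose edge, an ordinary half-edge, or a \emph{slot} of some piece. A slot is a place for an edge of that piece, which we will choose later. No loose edge is selected twice, since all its variables are incident to $u^+$, where $u$ is its owner. Each loose edge and each ordinary half-edge is selected with probability exactly $2/D$. Crucially, $u^-$ never selects an edge owned by $u$. This gives the following property.
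\begin{itemize}
\item[(F1)] If a loose edge owned by $u$ is selected, then the other selection at $u$ has an earlier time.
\end{itemize}

Let $Q$ be a piece which is not a root. Call $v\in V(Q)$ a \emph{link} of $Q$ if one of its selections is a slot of $Q$ and the other is earlier than $Q$. We claim that whp the following holds.
\begin{itemize}
\item[(F2)] Every piece $Q$ which is not a root has at least $\eps|Q|/4$ links.
\end{itemize}
Indeed, let $V'$ be the set of $v\in V(Q)$ with $\aft_Q(v)\le1/4$. Then $|V(Q)\setminus V'|\le4\delta|Q|$. At $v\in V'$, all elements later than $Q$ are late. So $v$ is a link if $v^+$ selects a slot of $Q$ and $v^-$ does not. The number of links is therefore at least the sum over $v\in V'$ of the slot variable at $v^+$ minus the slot variable at $v^-$.

Let $fD$ and $f'D$ be the numbers of elements at $v$ before and after $Q$. The expectation of this difference is $2/D$ times the number of late edges of $Q$ at $v$ minus the number of early ones. Since $f\le1/2+2\gamma+2\eta$, this is at least
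\[
2\big(\min\{f,1/2-\gamma\}-\max\{f-1/2-\gamma,0\}-f'\big)-O(1/D)\ge\bef_Q(v)-2\aft_Q(v)-O(\eta).
\]
So the sum has expectation at least $\eps|Q|/2$. Now (F2) follows by applying Lemma~\ref{round} to each class of $Q$.

Next let $K$ be a class of a root. Each vertex with a half-edge in $H_K$ has at least $1.79$ slots of this root in expectation. So by Lemma~\ref{round}, whp at least $D/2$ of these vertices have two such slots. Choose $\tau_K$ of them uniformly at random, and at each replace one slot by its half-edge. Call these vertices \emph{opened}. A given vertex is opened with probability $O(1/D)$. Since $1\le\tau_K\le4$, we have the following.
\begin{itemize}
\item[(F3)] Every root has a slot at an opened vertex, and has two slots at some other vertex.
\end{itemize}
Now a piece $Q$ has $z_Q$ slots in each class if it is bipartite, and $2z_Q$ slots otherwise.

\subsection{Filling the pieces}\label{sec:fill}
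By (F1), the selected loose edges contain no cycle. So they partition the vertex set into (possibly trivial) paths, each end of which is a slot or a half-edge. Regard these paths as the edges of a multigraph. Its nodes are the classes of the pieces, together with one further node for all the half-edges. For each bipartite piece $Q$ with $z_Q$ odd, add a dummy edge between its two classes. Now all degrees are even. Decompose the multigraph into cycles (allowing loops and double edges), and orient each cycle independently at random.

This turns each slot into an \emph{in-slot} or an \emph{out-slot}. Each vertex has one incoming and one outgoing selection. A non-bipartite piece has equally many in-slots and out-slots, and we say that its slots form one \emph{block}. A bipartite piece gives two blocks, each consisting of the out-slots in one class and the in-slots in the other. These also have equally many in-slots and out-slots. Each cycle of the multigraph affects at most four slots of a piece. So (F2) implies that whp every block of a piece which is not a root contains the slot of a link.

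Fix a piece $Q$. For $v\in V(Q)$ put $y_v:=d_Q(v)/D\ge1/9$. Let $\xi_v^+$ and $\xi_v^-$ indicate that $v$ has an out-slot or an in-slot of $Q$, respectively. Then $\ex\xi_v^\pm=y_v\pm O(1/D)$. Moreover, for each class $K$ and any fixed symmetric matrices $B_v$, whp
\begin{equation}\label{conc}
\Big\|\sum_{v\in K}(\xi_v^\pm-y_v)B_v\Big\|\le L^3\Big\|\sum_{v\in K}B_v^2\Big\|^{1/2}.
\end{equation}
To see this, apply Lemma~\ref{round} to the slot variables and Theorem~\ref{azuma} to the orientation. The weights of the half-edges in $H_K$ and the opened vertices only add an error of $O(\max\|B_v\|)$.

For each block of $Q$, define a matrix $W$ with rows indexed by its out-slots and columns by its in-slots. Put $w_{uv}:=1/(Dy_uy_v)$ if $uv$ is an edge of $Q$ in $G'$, and $w_{uv}:=0$ otherwise. All entries are at most $81/D$. By~\eqref{conc}, whp all row and column sums are $1\pm O(L^3/\sqrt D)$.

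Let $N$ be the normalised matrix of $Q\cap G'$, with the same index sets as $N(Q)$. As $G'$ is good, $\|N-N(Q)\|=O(\eta)$, so $s_2(N)\le1-\phi/2$. Apart from zero rows and columns, $W$ is obtained from $N$ (or its transpose) as in Lemma~\ref{factor}, with $\alpha_u=\xi_u^+/y_u$ and $\alpha'_v=\xi_v^-/y_v$. Apply~\eqref{conc} to the matrices $R_u/y_u$ and $C_v/y_v$ from that lemma. It shows that whp $s_2(W)\le1-\phi/2+O(L^3D^{-1/4})$. So whp $W$ is $(\theta,\phi/4)$-expanding for every block. We condition on all the high probability events so far.

Match the outgoing half-edges arbitrarily to the incoming ones. For the moment, also match the out-slots of each block arbitrarily to its in-slots. Together with the selected loose edges, this defines a permutation of the vertex set. We now process the blocks one at a time. Deleting the current matching of a block leaves paths, each running from one of its in-slots to one of its out-slots. Index both the rows and the columns of $W$ by these paths, and apply Lemma~\ref{hamilton}. This gives a new matching for the block, consisting of edges of $G'$. It merges all cycles through the block into one, and does not affect any other cycle. So at the end, for every block, all its slots lie on a single cycle of the permutation.

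Let $F$ consist of the selected loose edges, the selected half-edges (including those at opened vertices) and the final matchings.

\begin{claim}
$F$ is an open $2$-factor.
\end{claim}

\begin{proof}
It suffices to show that every cycle of the permutation uses a half-edge. (In particular, no edge is then used in both directions.) Suppose that some cycle does not, and consider an edge on it with the earliest time. By (F1) this edge is not loose. So it lies in a piece $Q$, and the cycle passes through all slots of some block of $Q$. If $Q$ is not a root, then the cycle passes through a link. So it uses an element earlier than $Q$, a contradiction. If $Q$ is a root, then by (F3) the cycle passes through all slots of $Q$. Indeed, if there are two blocks, then a vertex with two slots has one in each. So the cycle contains an opened vertex, which is again a contradiction.
\end{proof}

Property (ii) of Lemma~\ref{step} holds since $|H_K\cap F|=\tau_K$, and $F$ has exactly $z_Q$ edges in $Q$. For (i), we have already dealt with loose edges and half-edges. Consider a vertex $u$ of a piece $Q$. By Lemma~\ref{hamilton}, the probabilities that $F$ uses the edges $uv$ of $Q$ in the direction from $u$ to $v$ differ from the numbers $\ex(\xi_u^+\xi_v^-)/(Dy_uy_v)$ by $O(\beta)$ in total. For a suitable fixed choice of signs $s_v$,
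\[
\sum_{v\in N_Q(u)}\Big|\frac{\ex(\xi_u^+\xi_v^-)}{Dy_uy_v}-\frac1D\Big|\le\frac{|\ex\xi_u^+-y_u|}{y_u}+\frac1{Dy_u}\,\ex\Big|\sum_{v\in N_Q(u)}s_v\frac{\xi_v^--y_v}{y_v}\Big| .
\]
By~\eqref{conc} this is $O(L^3/\sqrt D)\le\beta$. The same holds for the opposite direction, and $u$ lies in at most $8$ pieces. This proves Lemma~\ref{step}, and hence Proposition~\ref{bulk}.

\subsection{Absorbing the leftover}
Remove the $d/2-\ell=k-a-\ell$ open $2$-factors given by Proposition~\ref{bulk} from $G_0$. This leaves a $2\ell$-regular graph $J$ with half-edges. It remains to decompose the edges of $A\cup J$ into $a+\ell$ linear forests.

Recall that every edge of $A=F_1\cup\dots\cup F_a$ goes from some label $i$ to label $i+1$. Split $\mathbb Z_p$ into $a'$ intervals of length $4aL$, called \emph{zones} and numbered $1,\dots,a'$. An edge belongs to the zone containing the label of its initial vertex. Let $z^+(v)$ and $z^-(v)$ be the zones of the edges leaving and entering $v$. For each $z\le a'$, call the edges of $F_z$ in zone $z$ \emph{protected}. Let $H'$ consist of the unprotected edges of $A$. Let $Y^\pm$ be the set of vertices $v$ which lie in $Z_i^\pm$ for some $i\ne z^\pm(v)$. Then
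\begin{equation}\label{degH}
a-2\le d_{H'}^\pm(v)\le a-1-1_{Y^\pm}(v).
\end{equation}

All vertices in a given in- or outneighbourhood have the same label. So by Lemma~\ref{levels}(ii), each such neighbourhood in $H'$ contains $\eps a/4\pm2L^2\sqrt a$ vertices of each of $Y^+$ and $Y^-$. Thus we can apply Lemma~\ref{levels} to $H'$, $Y^\pm$ and $J$, with $t=10\ell$, $j=\ell$, $\zeta=\eps/4$, $\kappa=a^{-1/3}$ and $r=a$. We obtain $10\ell$ edge-disjoint linear forests which cover all edges of $J$. By~\eqref{degH}, the unused edges of $H'$ form a digraph with in- and outdegrees at most $a-1-9\ell=a'-1$.

Give the protected edges in zone $z$ colour $z$. For each label $i$ in zone $z$, the unused edges of $H'$ from label $i$ to label $i+1$ form a bipartite graph of maximum degree at most $a'-1$. By K\"onig's theorem, it has a proper edge colouring with the colours in $[a']\setminus\{z\}$. Now every colour class has in- and outdegrees at most $1$. A cycle of colour $z$ would pass through all the labels in order. So it would cross zone $z$ along a path in $F_z$ with $4aL$ edges, contrary to Lemma~\ref{levels}(i). Hence each colour class is a linear forest.

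Altogether we have decomposed $G$ into $(k-a-\ell)+10\ell+a'=k$ linear forests. This completes the proof of Theorem~\ref{main}.

\section{The proof of Corollary~\ref{cor}}\label{sec:cor}

A linear forest has at most two edges at each vertex, so $\la(G)\ge\lceil\Delta/2\rceil$. If $G$ is regular, then it has $\Delta n/2$ edges, while a linear forest has fewer than $n$. So in this case $\la(G)>\Delta/2$. Together with Theorem~\ref{main}, these bounds give (i).

For (ii), take a decomposition into $(\Delta+1)/2$ linear forests. At any vertex, their degrees are at most $2$ and sum to $\Delta$. So exactly one of them has degree $1$ there, and all the others have degree $2$.\qed

\end{document}
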